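# Mixing at the Viscous Rate for Stochastic 2D Navier–Stokes Equations with Applications to the Inviscid Limit

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the stochastic two-dimensional Navier–Stokes equation on the torus as the viscosity $\nu$ tends to zero. The noise is fixed: it is the sum of an arbitrary smooth white-in-time force and a space-time white noise of arbitrarily small amplitude. Outside the exactly Gaussian case, a mixing rate of order $\nu$ was known only for Galerkin truncations. We prove that the full equation mixes in total variation at rate $c\nu$, and that the corresponding mixing time $1/\nu$ is sharp up to a logarithm. We deduce that the rescaled invariant measures converge in total variation as $\nu\to0$, with no extraction of subsequences. If an arbitrarily small biharmonic dissipation is added, together with the matching noise, we also identify the limit. In that case the energy and enstrophy injected by the smooth force are carried through arbitrarily high wavenumbers, and the mixing time is $o(1/\nu)$.

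## 1 Introduction

The velocity $u$ and the pressure $\pi$ of an incompressible fluid on $\mathbb T^2=(\mathbb R/2\pi\mathbb Z)^2$, with viscosity $\nu>0$ and external force $f$, satisfy
$$\partial_tu-\nu\Delta u+(u\cdot\nabla)u=-\nabla\pi+f,\qquad \operatorname{div}u=0 .$$
We take $f$ Gaussian and white in time, and project onto divergence-free fields of mean zero. With the Stokes operator $A$, the nonlinearity $B$ and a cylindrical Wiener process $W$, we obtain the case $\eta=0$ of
$$du+[\nu(A+\eta A^2)u+B(u)]\,dt=G\,dW,\qquad u(0)=x. \tag{1.1}$$
Our main concern is $\eta=0$. We allow any fixed $\eta\ge0$ because the proofs are the same, and because more can be said when $\eta>0$.

At fixed viscosity the ergodic theory is well developed. Flandoli and Maslowski [FM95] and Ferrario [Fer97] proved uniqueness of the invariant measure and strong mixing for noises such as $G=A^{-s}$ with $3/8<s\le1/2$. Ferrari [Fer24] reached $s>1/4$. For degenerate noises see [HM06, KS12]. For space-time white noise on the torus the invariant measure is an explicit Gaussian [DPD02], and exponential convergence follows from Gaussian functional inequalities [Deb03]. This explicit structure is lost when the forcing of a single mode is changed. For such perturbations, Hairer and Rosati [HR24] proved global existence. Hairer and Zhao [HZ24] proved exponential mixing under a smallness condition, which after scaling requires the high-frequency amplitude of the noise to be at most $c\nu^{3/2}$.

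Statistical hydrodynamics, however, is concerned with the limit $\nu\to0$ at fixed $G$. Two basic questions arise.

*How long does the flow take to reach statistical equilibrium?* The usual proofs wait for the noise to become exceptionally small, and they give rates that are exponentially small in a power of $1/\nu$. Bedrossian and Liss [BL21] obtained the optimal rate $c\nu$ for Galerkin truncations, with $c$ depending on the truncation. They describe the infinite dimensional problem as out of reach, and observe that anomalous dissipation might make the rate larger than any finite dimensional system allows.

*Does the equilibrium have an inviscid limit?* Kuksin [Kuk04] showed that, for smooth noise, the stationary laws of $\sqrt\nu\,u$ converge weakly along subsequences to invariant measures of the Euler equation. See also [KS12, GSV15], and [BF24] for the hyperviscous equation. These results neither identify the limit nor show that it is unique. Sznitman and Widmayer [SW26] identify the limit of the energy–enstrophy process in a finite dimensional model with additional random stirring.

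We answer both questions for $GG^*=\sigma^2(I+\eta A)+Q$, where $\sigma>0$ may be arbitrarily small and $Q$ is a smooth covariance of arbitrary size. The operator $Q$ need not be diagonal or homogeneous in space.

In Section 3 we prove that the invariant measure $\mu_\nu$ attracts every solution in total variation at rate $c\nu$, with $c$ independent of $\nu$ (Theorem 3.1). For $\eta=0$, the mixing time from initial laws of bounded density lies between $c/(\nu\log\nu^{-1})$ and $C/\nu$. The new *a priori* estimates concern the density of the law with respect to the enstrophy measure. That measure is not invariant, but the nonlinearity still disappears from the estimates.

In Section 4 we prove that the rescaled measures $\mu_\nu$ converge in total variation (Theorem 4.1). For every $\eta>0$ we show that the limit is Gaussian and independent of $Q$, that the limiting fluxes equal the injection rates, and that the mixing time is $o(1/\nu)$ (Theorem 4.2). The acceleration envisaged in [BL21] therefore does occur.

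**Remark 1.1.** (i) The assumption $\sigma>0$ is essential to the method, and our constants degenerate as $\sigma\to0$. We do not treat purely smooth noise or no-slip walls. For $\eta=0$ we prove that the inviscid limit exists, but we do not identify it.

(ii) Several ideas are borrowed.

- Lemma 3.2 uses the decay of Rényi entropy under a logarithmic Sobolev inequality, as in [VW19].
- Lemma 3.3 adapts Nash's logarithmic estimate [Nas58], and Lemma 3.5 follows Coulhon's approach to ultracontractivity [Cou96].
- The role of Sobolev first integrals in problems with a large divergence-free drift is known from [BHN05, CKRZ08, BvR14].
- The test functions in Lemma 4.3 are in the spirit of the variational bounds of [LRY05].

## 2 Preliminaries

### 2.1 Functional setting

We give $\mathbb T^2$ its normalized Lebesgue measure, and write $\langle\cdot,\cdot\rangle$ for the $L^2$ product. Let $H$ be the space of divergence-free $L^2$ fields of mean zero. Set $\mathcal C^s=B^s_{\infty,\infty}$ and $\delta=1/10$. The phase space $X$ is the closure in $\mathcal C^{-\delta}$ of the trigonometric polynomials in $H$.

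We identify a velocity $U$ with its vorticity $\xi=\operatorname{curl}U$. For $k\in\mathbb Z^2\setminus\{0\}$, let $\xi_k$ be the coordinates of $\xi$ in the real orthonormal Fourier basis, and let $\hat\xi_k$ be its complex Fourier coefficients. Then
$$|\xi|_{-2}^2:=\sum_k|k|^{-4}\xi_k^2\le C\|U\|_X^2 .$$
The operators $A=-\Delta$ and $\Lambda=A+\eta A^2$ act on both velocities and vorticities. So does the projector $\Pi_n$ onto the modes $|k|_\infty\le n$, whose range we call $E_n$.

The *enstrophy measure* $\gamma$ is the law under which the $\xi_k$ are independent standard Gaussians. Under $\gamma$, the norm $\|U\|_{\mathcal C^{-s}}$ has all moments for every $s>0$. Integrals with no measure indicated, densities and the norms $\|\cdot\|_q$ all refer to $\gamma$.

We write $D$ for the gradient in the variables $\xi_k$, and $\mathbb E_n$ for the conditional expectation given $\Pi_n\xi$. Functions on $E_n$ are viewed as functions of $\xi$. A *polynomial* always depends on finitely many coordinates. The total variation norm is normalized to agree with the $L^1$ norm of densities.

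### 2.2 Brownian noise

Throughout the paper we assume
$$GG^*=\sigma^2(I+\eta A)+Q,\qquad \sigma>0,\quad Q\ge0,\quad \operatorname{Tr}(A^3Q)<\infty. \tag{H}$$
Define
$$K=\sigma^{-2}\operatorname{curl}\,Q\,\operatorname{curl}^*,\qquad \kappa=1+\operatorname{Tr}K,\qquad p=1+\frac1{2\kappa}\le\frac32,$$
and let $p'$ be the exponent conjugate to $p$. Then
$$\Lambda\ge I,\qquad 0\le K\le\kappa I,\qquad \langle K\xi,\xi\rangle\le C|\xi|_{-2}^2. \tag{2.1}$$
Unless otherwise stated, $c$ and $C$ are positive constants depending only on $\sigma,\eta,Q$.

### 2.3 Operators

The Euler vector field $b(\xi)=-U\cdot\nabla\xi$ has Fourier coefficients
$$\hat b_k=\sum_{q+r=k}\beta(q,r)\,\hat\xi_q\hat\xi_r,\qquad \beta(q,r)=\tfrac12(q^\perp\!\cdot r)\big(|r|^{-2}-|q|^{-2}\big).$$
Thus $\beta$ is the symmetrization of $-(q^\perp\!\cdot r)|q|^{-2}$. For $q+r=k$ we have
$$|\beta(q,r)|\le\frac{|k|}{|q|\wedge|r|},\qquad\text{and}\qquad |\beta(q,r)|\le C\frac{|k|^2}{|q|^2}\quad\text{if }|q|\ge2|k|. \tag{2.2}$$

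Call a monomial in the $\hat\xi_q$ *reduced* if no two of its indices are opposite. Distinct reduced monomials are orthogonal in $L^2(\gamma)$. Hence the truncations $b^n(\xi)=\Pi_nb(\Pi_n\xi)$ satisfy
$$\|\hat b^n_k\|_2^2\le C\sum_{q+r=k}\beta(q,r)^2\le C|k|^2\log(1+|k|), \tag{2.3}$$
and $\hat b_k^n$ converges in $L^2(\gamma)$. The limit defines $b$, and hence $B$, almost everywhere for $\gamma$.

Put $\mathcal A=\langle b,D\rangle$ and $\mathcal A_n=\langle b^n,D\rangle$. On $E_n$ the field $b^n$ is divergence-free, and it is orthogonal to both $\xi$ and $A^{-1}\xi$. In particular, $\mathcal A_n$ is antisymmetric with respect to $\gamma$ and annihilates radial functions.

### 2.4 Abstract equation

Set
$$U(t)=\frac{\sqrt{2\nu}}{\sigma}\,u(t/\nu),\qquad R=\frac{\sigma}{\sqrt{2\nu^3}}.$$
We assume that $\nu\le\nu_0$, where $\nu_0\le1/2$ is chosen so that $R\ge2$. In terms of $\xi=\operatorname{curl}U$ and a new Wiener process, (1.1) becomes
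$$d\xi=[-\Lambda\xi+Rb(\xi)]\,dt+\sqrt{2(\Lambda+K)}\,dW. \tag{2.4}$$
The viscosity now enters only through $R$.

The Galerkin approximation $U_n$, with vorticity $\xi^n$, is obtained by replacing $b$ with $b^n$ and projecting the noise. It is a non-explosive elliptic diffusion on $E_n$ with generator $\mathcal L+R\mathcal A_n$, where
$$\mathcal L=\operatorname{Tr}[(\Lambda+K)D^2]-\langle\Lambda\xi,D\rangle .$$
On $E_n$, the letter $K$ stands for $\Pi_nK\Pi_n$, which still satisfies (2.1).

Solutions of (2.4) are understood in the sense of Da Prato and Debussche [DPD02]. The appendix recalls the definition and proves the following quantitative form of their local theory.

**Proposition 2.1.** *For every $x\in X$, equation (2.4) has a unique maximal solution $U\in C([0,\zeta);X)$ with $U(0)=x$. These solutions form a Markov family and have the following properties.*

1. *There is a random variable $Z\ge1$ with $\mathbb EZ\le C$ such that, on $\{Z\le\ell\}$,*
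$$\zeta>\tau:=c\,[R(\|x\|_X+\ell)]^{-4},\qquad \sup_{t\le\tau}\|U(t)\|_X\le C(\|x\|_X+\ell).$$
2. *On $\{\zeta<\infty\}$ we have $\int_0^\zeta\|U\|_X^4\,dt=\infty$.*
3. *If $U_n(0)\to x$ in $X$, then $U_n\to U$ in $C([0,T];X)$ in probability on $\{T<\zeta\}$.*

### 2.5 Gaussian inequalities

We use three standard facts, all with constants independent of the dimension [Gro75, Pis86].

- We have $\operatorname{Var}(w)\le\int|Dw|^2$, and $\int g\log g\le\frac12\int|Dg|^2/g$ for probability densities $g$.
- On polynomials of bounded degree, the norms $\|\cdot\|_q$ with $1\le q<\infty$ are equivalent.
- Pisier's inequality holds: $\|f-\int f\|_q\le C_q\|Df\|_q$.

Write $[f]=\|\,|\Lambda^{1/2}Df|\,\|_p$. Pisier's inequality in the high modes gives $\|f-\mathbb E_Nf\|_p\le C\|(I-\Pi_N)Df\|_p$. Since $p\le2$, Minkowski's inequality then yields
$$\|f-\mathbb E_Nf\|_p\le \frac CN[f],\qquad \eta\sum_{N\text{ dyadic}}N^4\|f-\mathbb E_Nf\|_p^2\le C[f]^2. \tag{2.5}$$
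By the first bound, Rellich's theorem and uniform integrability,
$$\{f:\|f\|_p+[f]\le1\}\ \text{ is relatively compact in }L^1(\gamma). \tag{2.6}$$

## 3 Main result

Let $P_t$ be the Markov semigroup of (1.1), and let $\gamma_\nu$ be the image of $\gamma$ under $U\mapsto\sigma U/\sqrt{2\nu}$. Given an invariant measure $\mu_\nu$, define the mixing time
$$T_\nu(\varepsilon)=\inf\{t:\ \|P_t^*m-\mu_\nu\|_{TV}\le\varepsilon\ \text{ for all probability measures }m\le2\gamma_\nu\}.$$

**Theorem 3.1.** *Assume (H) and let $\eta\ge0$. There are $c,C,\varepsilon_0>0$, independent of $\nu\in(0,\nu_0]$, with the following properties.*

*(i) Solutions of (1.1) are global for every $x\in X$. There is exactly one invariant probability measure $\mu_\nu$ on $X$. It is equivalent to $\gamma_\nu$, and its density has norm at most $2$ in $L^p(\gamma_\nu)$.*

*(ii) For every $x\in X$ and $t\ge0$,*
$$\|P_t^*\delta_x-\mu_\nu\|_{TV}\le C(\nu^{-1}+\|x\|_X)\,e^{-c\nu t}.$$

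*(iii) For every probability density $f\in L^p(\gamma_\nu)$ and every $t\ge0$,*
$$\Big\|\frac{d(P_t^*(f\gamma_\nu)-\mu_\nu)}{d\gamma_\nu}\Big\|_{L^p(\gamma_\nu)}\le C\|f\|_{L^p(\gamma_\nu)}\,e^{-c\nu t}.$$

*(iv) If $\eta=0$ and $0<\varepsilon\le\varepsilon_0$, then*
$$\frac{c}{\nu\log(1/\nu)}\le T_\nu(\varepsilon)\le\frac{C\log(1/\varepsilon)}{\nu}.$$

The proof is organized as follows.

1. We bound the densities of the Galerkin approximations from above and below, uniformly in $n$ and $R$. This gives a uniform spectral gap.
2. We show that a Dirac mass instantly acquires a density, with a quantitative bound, and then pass to the limit $n\to\infty$.
3. We obtain the lower bound in (iv) from the slow variation of the renormalized energy.

### 3.1 Finite dimensional approximations

Let $f_t=S^n_tf$ be the density of $\xi^n(t)$ when $\xi^n(0)$ has density $f$. Gaussian integration by parts gives
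$$\frac d{dt}\int\varphi f_t=R\int f_t\,\mathcal A_n\varphi-\int\big\langle(\Lambda+K)Df_t-f_tK\xi,\,D\varphi\big\rangle . \tag{3.1}$$
Since $\int\mathcal A_n\Phi(f_t)=0$, the term containing $R$ does not contribute to the derivative of any functional $\int\Phi(f_t)$. Lemma A.1 justifies the computations below.

Let $\mathcal B$ be the set of probability densities with $\|f\|_p\le8$.

**Lemma 3.2.** *For every probability density $f\in L^p$,*
$$\|S_t^nf\|_p\le2\,\|f\|_p^{\exp(-t/p)}.$$
*If $f\in\mathcal B$, then also $\int_0^1[S^n_tf]^2\,dt\le C$.*

*Proof.* Put
$$h=\frac1{p-1}\log\int f_t^p\ge0,\qquad g=\frac{f_t^p}{\int f_t^p},\qquad I_M=\int\frac{\langle M Dg,Dg\rangle}{g}\quad(M=\Lambda,K).$$
By (3.1),
$$h'=-\frac1p(I_\Lambda+I_K)+\int\langle K\xi,Dg\rangle .$$
Integration by parts gives $\int\langle K\xi,Dg\rangle=\int\langle K\xi,\xi\rangle g-\operatorname{Tr}K$. Consequently
$$0\le\int\frac{|K^{1/2}(Dg-g\xi)|^2}{g}=I_K-\int\langle K\xi,Dg\rangle+\operatorname{Tr}K .$$
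Our choice of $p$ gives $(p-1)I_K\le\frac12I_\Lambda$. Therefore
$$h'+\frac1{2p}I_\Lambda\le\kappa. \tag{3.2}$$

Jensen's inequality gives $\int g\log f_t^{1-p}\le\log\int gf_t^{1-p}=-(p-1)h$, that is, $\int g\log f_t\ge h$. Hence
$$\tfrac12I_\Lambda\ge\int g\log g=p\int g\log f_t-(p-1)h\ge h .$$
It follows that $h(t)\le e^{-t/p}h(0)+p\kappa$. This proves the first claim, since $\log\|f_t\|_p=\frac{p-1}{p}h$ and $e^{(p-1)\kappa}<2$.

By Hölder's inequality, $[f_t]^2\le\|f_t\|_p^2\,I_\Lambda$. Integrating (3.2) proves the second claim. ∎

**Lemma 3.3.** *There is a constant $C_1$ such that $\int\log_-(S_2^nf)\le C_1$ for all $f\in\mathcal B$.*

*Proof.* We have $\|f_t\|_p\le16$ and $\int_{\{f_t\ge1/2\}}f_t\ge\frac12$. By Hölder's inequality,
$$\gamma(f_t\ge\tfrac12)\ge m:=32^{-p'}.$$
Let $w=\log(f_t+\varepsilon)$. By (3.1) and Young's inequality,
$$\frac d{dt}\int w=\int\langle(\Lambda+K)Dw,Dw\rangle-\int\frac{f_t}{f_t+\varepsilon}\langle K\xi,Dw\rangle\ge\operatorname{Var}(w)-\frac\kappa4 .$$
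Set $y=-\int w-\log2$. Whenever $y>0$ we have $\operatorname{Var}(w)\ge my^2$, and so $y'\le-my^2+\kappa/4$. Thus
$$y(t)\le(mt)^{-1}+\sqrt{\kappa/(4m)},$$
whatever the value of $y(0)$. Let $\varepsilon\to0$ and use $\int\log_+f_t\le1$. ∎

**Proposition 3.4.** *The semigroup $S^n_t$ has an invariant density $\rho^n$ with*
$$\|\rho^n\|_p\le2,\qquad[\rho^n]\le C,\qquad\int\log_-\rho^n\le C. \tag{3.3}$$
*For every probability density $f\in L^p$,*
$$\|S^n_tf-\rho^n\|_p\le C\|f\|_p\,e^{-ct},\qquad \|S^n_tf-\rho^n\|_1\le C(1+\log\|f\|_p)\,e^{-ct}. \tag{3.4}$$

*Proof.* Let $f,g\in\mathcal B$. By Lemma 3.3, each of $S_2^nf$ and $S_2^ng$ is at least $e^{-4C_1}$ outside a set of measure at most $1/4$. They therefore dominate a common nonnegative function of mass $\theta=\frac12e^{-4C_1}$.

Both have $L^p$ norm at most $4$ by Lemma 3.2, since $e^{-2/p}<1/3$. Subtracting the common part gives
$$S_2^n(f-g)=(1-\theta)(\tilde f-\tilde g),\qquad \tilde f,\tilde g\in\mathcal B .$$
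By iteration, $\|S_t^n(f-g)\|_p\le Ce^{-ct}$, and we may take $c\le1/p$.

In particular $S_t^n1$ is Cauchy in $L^p$ as $t\to\infty$. Its limit $\rho^n$ is invariant and has norm at most $2$. The other two bounds in (3.3) follow from Lemmas 3.2 and 3.3 with $f=\rho^n$.

For general $f$, the density $\rho^n+(f-\rho^n)/\|f\|_p$ belongs to $\mathcal B$. This gives the first bound in (3.4). For the second, Lemma 3.2 shows that $S^n_{t_0}f\in\mathcal B$ at $t_0=p\log(1+\log\|f\|_p)$, and $e^{ct_0}\le1+\log\|f\|_p$. ∎

### 3.2 Regularization of Dirac masses

**Lemma 3.5.** *Let $L\ge1$ and $0<t\le1$. For any starting point, the law of $\xi^n(t)$ restricted to the event $\{\sup_{s\le t}|\xi^n(s)|_{-2}<L\}$ has a density $g_t$ with*
$$\|g_t\|_2\le\exp(CL^2t^{-2}).$$

*Proof.* Let $O=\{\xi\in E_n:|\xi|_{-2}<L\}$. We may assume that the process starts in $O$. For $t>0$, the function $g_t$ is a smooth solution of the forward equation in the bounded ellipsoid $O$. It vanishes on $\partial O$ and has mass at most one. Extend it by zero, and put
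$$y=\int g_t^2,\qquad h=\log y,\qquad\mathcal D=\int\langle A\,Dg_t,Dg_t\rangle .$$
By (3.1), Young's inequality and (2.1),
$$\tfrac12y'\le-\mathcal D+\tfrac14\int\langle K\xi,\xi\rangle g_t^2\le-\mathcal D+CL^2y. \tag{3.5}$$

Let $M_r$ be the Ornstein–Uhlenbeck semigroup associated with the form $\mathcal D$. Its kernel with respect to $\gamma$ is positive definite. By Mehler's formula, its diagonal is
$$\prod_{|k|_\infty\le n}(1-e^{-2r|k|^2})^{-1/2}\exp\frac{\xi_k^2}{1+e^{r|k|^2}}\le\exp\big(Cr^{-1}+Cr^{-2}|\xi|_{-2}^2\big).$$
For $r\le1$ the kernel is therefore at most $\exp(C_0L^2r^{-2})$ on $O\times O$. Jensen's inequality for the spectral measure of $g_t$ gives
$$y\,e^{-r\mathcal D/y}\le\int g_t\,M_rg_t\le\exp(C_0L^2r^{-2}).$$
If $h\ge2C_0L^2$, the choice $r=L(2C_0/h)^{1/2}$ yields $\mathcal D/y\ge ch^{3/2}/L$.

By (3.5), we then have $h'\le-ch^{3/2}/L$ whenever $h\ge CL^2$. Integration gives $h(t)\le CL^2t^{-2}$, regardless of the behaviour of $h$ near time zero. ∎

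### 3.3 Passage to the limit

*Proof of Theorem 3.1 (i)–(iii).* We work with (2.4).

*Step 1.* Let $U(0)$ have density $f\in L^p$, and take $U_n(0)=\Pi_nU(0)$, which has density $\mathbb E_nf$. Lemma 3.2 and Hölder's inequality give
$$\sup_n\mathbb E\int_0^T\|U_n\|_X^4\,dt<\infty .$$
By Fatou's lemma and parts 2 and 3 of Proposition 2.1, $\zeta=\infty$ almost surely. Moreover $U(t)$ has a density $S_tf$, which is the weak $L^p$ limit of $S_t^n\mathbb E_nf$.

By (2.6) and (3.3), the sequence $\rho^n$ is relatively compact in $L^1$. For any limit point $\rho_R$, lower semicontinuity gives (3.4) for $S_t$ and $\rho_R$. In particular $\rho_R=\lim_{t\to\infty}S_t1$. Thus $\rho_R$ is invariant, and the whole sequence $\rho^n$ converges to it.

By Fatou's lemma, $\|\rho_R\|_p\le2$ and $\int\log_-\rho_R\le C$. In particular $\rho_R>0$ almost everywhere. Undoing the scaling defines $\mu_\nu$ and proves (iii).

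*Step 2.* Let $U(0)=x\in X$ and $\ell\ge1$. Take $\tau\le1$ as in Proposition 2.1 and $L=C(\|x\|_X+\ell)$. The event
$$\Omega'=\{\zeta>\tau,\ \sup_{s\le\tau}|\xi(s)|_{-2}<L\}$$
has probability at least $1-C/\ell$. Choose Galerkin initial data converging to $x$. For every bounded continuous cylindrical $\varphi\ge0$, Lemma 3.5 and Fatou's lemma give
$$\mathbb E[\varphi(\xi(\tau));\Omega']\le\exp(CL^2\tau^{-2})\,\|\varphi\|_2 .$$
Hence the law of $\xi(\tau)$ on $\Omega'$ has a density $g$ with $\log\|g\|_2\le CR^8(\|x\|_X+\ell)^{10}$.

By Step 1 and the Markov property, $\mathbb P(\zeta<\infty)\le C/\ell$. Since $\ell$ is arbitrary, the solution is global.

Now apply the second bound in (3.4) to the probability density $g+1-\int g$. For $t\ge1$ we obtain
$$\|\operatorname{Law}U(t)-\rho_R\gamma\|_{TV}\le\frac C\ell+CR^8(\|x\|_X+\ell)^{10}e^{-ct}.$$
With $\ell=e^{ct/11}$, the right-hand side is at most $C(R+\|x\|_X)^{18}e^{-ct/11}$. The left-hand side never exceeds $2$, so we may take the power $1/27$ of this bound. With a new $c$,
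$$\|\operatorname{Law}U(t)-\rho_R\gamma\|_{TV}\le C(R+\|x\|_X)^{2/3}e^{-ct},\qquad t\ge0.$$
Since $R^{2/3}=C/\nu$, this implies (ii). Uniqueness of the invariant measure follows from (ii). ∎

### 3.4 Sharpness

*Proof of Theorem 3.1 (iv).* The upper bound follows from (iii). For the lower bound, let $\eta=0$ and $n\ge N=\lceil R^2\rceil$, and set
$$\mathcal E=\sum_{|k|_\infty\le N}|k|^{-2}(\xi_k^2-1).$$
For each $q<\infty$ we have $\|\mathcal E\|_q\le C_q$ and $\|\Lambda^{1/2}D\mathcal E\|_q\le C_q\sqrt{\log N}$.

Since $\mathbb E_N\Pi_Nb^n=b^N$ and $b^N$ conserves energy, $\mathbb E_N\mathcal A_n\mathcal E=0$. All the monomials in
$$\mathcal A_n\mathcal E=2\sum_{|k|_\infty\le N}|k|^{-2}\hat\xi_{-k}\hat b^n_k$$
are reduced, and each occurs at most six times. Hence (2.3) gives $\|\mathcal A_n\mathcal E\|_{p'}\le C\log N$. By (2.5),
$$R\,\Big|\int f\mathcal A_n\mathcal E\Big|=R\,\Big|\int(f-\mathbb E_Nf)\mathcal A_n\mathcal E\Big|\le C\frac{R\log N}{N}[f]\le C[f].$$
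Using (3.1) and Lemma 3.2, and then letting $n\to\infty$, we find
$$\Big|\int\mathcal E\,(S_tf-f)\Big|\le C\sqrt{t\log R},\qquad f\in\mathcal B,\ t\le1 .$$

Let $f$ be twice the indicator of the event that $|\xi_{(1,0)}|$ lies below its median. Then $d=\int\mathcal E(1-f)$ is a positive absolute constant. For $t\le c/\log R$, the function $g=S_t1-S_tf$ satisfies
$$\frac d2\le\int\mathcal Eg\le\|g\|_1^{1/2}\Big(\int\mathcal E^2|g|\Big)^{1/2}\le C\|g\|_1^{1/2}.$$
So one of $S_t1$ and $S_tf$ is at distance greater than a fixed $\varepsilon_0$ from $\rho_R$. Returning to the original time gives the claim. ∎

## 4 Application to the inviscid limit

The image of $\mu_\nu$ under $u\mapsto\sqrt{2\nu}\,u/\sigma$ is $\tilde\mu_\nu=\rho_R\gamma$. Up to a constant factor, this is Kuksin's normalization.

**Theorem 4.1.** *Assume (H) and let $\eta\ge0$. As $\nu\to0$, the measures $\tilde\mu_\nu$ converge in total variation to a probability measure $\tilde\mu_0$ equivalent to $\gamma$. The limit is infinitesimally invariant for the Euler equation: $\int\mathcal A\varphi\,d\tilde\mu_0=0$ for every polynomial $\varphi$.*

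The mean fluxes of energy ($j=0$) and enstrophy ($j=1$) out of the modes $|k|_\infty\le N$ are
$$\mathcal F^j_\nu(N)=\int\langle B(u),A^j\Pi_Nu\rangle\,d\mu_\nu(u).$$
They are well defined by Section 2.3 and Theorem 3.1 (i).

**Theorem 4.2.** *Assume (H) and let $\eta>0$. Then:*

*(i) $\tilde\mu_0=\gamma$, whatever the covariance $Q$;*

*(ii) $\nu T_\nu(\varepsilon)\to0$ as $\nu\to0$, for every $\varepsilon>0$;*

*(iii) for $j=0,1$ and every $N$,*
$$\lim_{\nu\to0}\mathcal F^j_\nu(N)=\tfrac12\operatorname{Tr}(A^j\Pi_NQ).$$

In particular, if $Q\neq0$ acts on finitely many modes, both limiting fluxes are positive and constant beyond those modes.

### 4.1 Existence of the limit

*Proof of Theorem 4.1.* By (2.6) and (3.3), all the $\rho_R$ lie in one compact subset of $L^1$. To prove convergence, it therefore suffices to show that $\int\varphi\rho_R$ converges for every smooth cylindrical $\varphi$ with $|\varphi|\le1$.

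*Step 1.* For $\lambda>0$ and $\operatorname{Re}\theta\ge0$, define on $E_n$
$$w_{R,n}(\xi)=\mathbb E\Big[\int_0^\infty e^{-\lambda t-\theta\int_0^t\langle K\xi^n,\xi^n\rangle ds}\,\varphi(\xi^n(t))\,dt\ \Big|\ \xi^n(0)=\xi\Big].$$
Fix a free ultrafilter $\mathcal U$ on $\mathbb N$, and put $F_R(\lambda,\theta)=\lim_{n\to\mathcal U}\int w_{R,n}$. This function is bounded by $1/\lambda$. By Montel's theorem it is holomorphic in $\operatorname{Re}\theta>0$.

Lemma 3.2 and (3.4), applied with $f=1$, give
$$|F_R(\lambda,\theta)-F_R(\lambda,0)|\le C|\theta|\lambda^{-2},\qquad\Big|\lambda F_R(\lambda,0)-\int\varphi\rho_R\Big|\le C\lambda .$$
Therefore, uniformly in $R$,
$$\Big|\lambda F_R(\lambda,\lambda^2)-\int\varphi\rho_R\Big|\le C\lambda .$$
It is thus enough to prove that $F_R(\lambda,\theta)$ converges as $R\to\infty$ for all $\lambda,\theta>0$. By Vitali's theorem, we need only consider real $\theta\ge1$.

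*Step 2.* Fix $\lambda>0$ and $\theta\ge1$. Constants may now depend on them. For functions on $E_n$, define
$$\|v\|_{(n)}^2=\int\Big(\langle\Lambda Dv,Dv\rangle+(1+\langle K\xi,\xi\rangle)v^2\Big),$$
$$a_n(w,v)=\int\Big(\langle(\Lambda+K)Dw,Dv\rangle-\langle K\xi,Dw\rangle v+(\lambda+\theta\langle K\xi,\xi\rangle)wv\Big).$$
The forms $a_n$ are bounded and coercive uniformly in $n$, because
$$|\langle K\xi,Dw\rangle w|\le\langle KDw,Dw\rangle+\tfrac14\langle K\xi,\xi\rangle w^2 .$$

By the Feynman–Kac formula and elliptic regularity, $w_{R,n}$ is a smooth bounded solution of
$$(\lambda+\theta\langle K\xi,\xi\rangle-\mathcal L-R\mathcal A_n)w=\varphi .$$
Test this equation with $\chi^2w$, where $\chi$ is a radial cutoff, so that $\mathcal A_n\chi=0$. Removing the cutoff gives $\|w_{R,n}\|_{(n)}\le C$. Testing with $\chi^2w_{R',n}$ gives, in the same way,
$$a_n(w_{R,n},w_{R',n})-\int\varphi\,w_{R',n}=R\int w_{R',n}\,\mathcal A_nw_{R,n}.$$
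The last integral is antisymmetric in $(R,R')$. Exchanging the two parameters shows that its absolute value is at most $C/R'$. Hence
$$\Big|a_n(w_{R,n},w_{R',n})-\int\varphi\,w_{R',n}\Big|\le C\frac R{R'}. \tag{4.1}$$

*Step 3.* Consider the sequences $(v_n)$ with $\sup_n\|v_n\|_{(n)}<\infty$, equipped with the $\mathcal U$-limit of the scalar products. Let $\mathscr H$ be the Hilbert space obtained by taking the quotient by null sequences and completing.

The $\mathcal U$-limit $a$ of the forms $a_n$ is bounded and coercive on $\mathscr H$. The functional $J(v)=\lim_{\mathcal U}\int\varphi v_n$ is bounded, and so is the family $w_R=(w_{R,n})_n$.

Let $v,v'$ be weak cluster points of $w_R$ as $R\to\infty$, possibly equal. In (4.1), take the limit along $\mathcal U$, then let $R'\to\infty$, and finally let $R\to\infty$. This gives $a(v,v')=J(v')$. Applying the identity to all four pairs formed from $v$ and $v'$, we obtain
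$$a(v-v',v-v')=0 .$$
Thus $w_R$ converges weakly. Since $F_R(\lambda,\theta)$ is a fixed bounded linear functional of $w_R$, it converges too.

*Step 4.* We have shown that $\rho_R\to\rho_\infty$ in $L^1$, and hence weakly in $L^p$. By Fatou's lemma, $\int\log_-\rho_\infty\le C$, so $\rho_\infty>0$ almost everywhere. For a polynomial $\varphi$, stationarity gives
$$\Big|\int\rho^n\mathcal A_n\varphi\Big|=\frac1R\Big|\int\rho^n\mathcal L\varphi\Big|\le \frac{C_\varphi}R .$$
Since $\mathcal A_n\varphi\to\mathcal A\varphi$ in $L^{p'}$, we may let $n\to\infty$ and then $R\to\infty$. ∎

### 4.2 Identification of the limit

The next lemma says that every centred observable is, up to high-frequency terms, a time derivative along the Euler flow.

**Lemma 4.3.** *Let $\psi$ be a polynomial with $\int\psi=0$. For all large $N$ there is a polynomial $\Psi_N$ on $E_{5N}$ such that, for all $n\ge20N$,*
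$$\mathbb E_N\Psi_N=0,\qquad\mathbb E_N\mathcal A_n\Psi_N=\psi,\qquad\|\Psi_N\|_{p'}\le C_\psi N,\qquad\|\mathcal A_n\Psi_N\|_{p'}\le C_\psi N^2 .$$

*Proof.* We allow complex coefficients and take real parts at the end. Write $\partial_k=\partial/\partial\hat\xi_k$. By the Hermite expansion and linearity, we may assume that $\psi=\hat\xi_{-k}\varphi-\partial_k\varphi$ for some $k$ and some polynomial $\varphi$. Then $\int F\psi=\int\varphi\,\partial_kF$ for every polynomial $F$. Constants below depend on $k$ and $\varphi$.

*Step 1.* Choose a nonzero smooth function $\chi\ge0$ supported in $[4,8]$, and set
$$a(y)=\chi(|y|)(k^\perp\!\cdot y)(k\cdot y),\qquad Y=\sum_{q+r=-k}a\Big(\frac{q-r}N\Big)\hat\xi_q\hat\xi_r .$$
Take $N\ge|k|$ so large that $\varphi$ is a function on $E_N$. The modes in $Y$ have modulus between $3N/2$ and $9N/2$, so they lie outside $E_N$. Hence $\mathbb E_NY=0$, and by orthogonality $\|Y\|_2\le CN$.

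Terms of $\hat b^n_j$ with fewer than two factors outside $E_N$ do not contribute to $\mathbb E_N(Y\hat b^n_j)$. By Wick's formula, $\mathbb E_N(Y\hat b_j^n)=-c_N\mathbf 1_{\{j=k\}}$, where, writing $y=(q-r)/N$,
$$c_N=-2\sum_{q+r=k}a(y)\beta(q,r)=\sum_{q+r=k}\frac{N^2\chi(|y|)(k^\perp\!\cdot y)^2(k\cdot y)^2}{2|q|^2|r|^2}.$$
This is a Riemann sum with a positive limit as $N\to\infty$.

Set $\Psi_N=\varphi Y/c_N$. For every polynomial $F$ on $E_N$,
$$\int F\mathcal A_n\Psi_N=-\frac1{c_N}\sum_j\int\varphi\,Y\,\hat b_j^n\,\partial_jF=\int\varphi\,\partial_kF=\int F\psi .$$
This proves the first three assertions.

By (2.3), $\mathcal A_n\varphi$ is bounded in every $L^q$, uniformly in $n$. The Leibniz rule and the equivalence of norms on polynomials therefore reduce the last assertion to $\|\mathcal A_nY\|_2\le CN^2$.

*Step 2.* With all indices restricted to the modes of $E_n$,
$$\mathcal A_nY=2\sum_{l+m+r=-k}a\Big(\frac{l+m-r}N\Big)\beta(l,m)\,\hat\xi_l\hat\xi_m\hat\xi_r .$$

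First consider the terms with $|l|,|m|,|r|\le20N$. This set of indices is invariant under permutations. We may thus replace $\beta(l,m)$ by $-(l^\perp\!\cdot m)|l|^{-2}$ and then symmetrize in $m$ and $r$. Since $a$ is even, the coefficient becomes
$$-\frac1{|l|^2}\Big[a\Big(\frac{m-r+l}N\Big)\,l^\perp\!\cdot m+a\Big(\frac{m-r-l}N\Big)\,l^\perp\!\cdot r\Big].$$
Now $l^\perp\!\cdot r=-l^\perp\!\cdot m-l^\perp\!\cdot k$, and $a$ is Lipschitz. So this coefficient is bounded by $C(|m|/N+1/|l|)\le C$.

The $O(N^4)$ reduced monomials contribute $O(N^2)$ to the $L^2$ norm, by orthogonality. The other monomials have one index equal to $-k$. There are $O(N^2)$ of them, so they too contribute $O(N^2)$.

In the remaining terms, $3N/2\le|r|,|l+m|\le9N/2$ and $|l|,|m|\ge15N$. All these monomials are reduced. By (2.2), the squared norm of their sum is at most
$$CN^2\sum_{|l|\ge15N}N^4|l|^{-4}\le CN^4 .\qquad∎$$

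*Proof of Theorem 4.2.* *Step 1.* Let $f\in\mathcal B$ and $f_t=S_t^n\mathbb E_nf$. Fix a centred polynomial $\psi$, on which constants may depend, and put
$$m(t)=\int\psi f_t,\qquad e_N(t)=\|f_t-\mathbb E_Nf_t\|_p .$$
Since $\|f_t\|_p\le16$, we have $|m|\le C$ and $|m'|\le CR$. Lemma 4.3 gives
$$\Big|m-\int f_t\,\mathcal A_n\Psi_N\Big|\le CN^2e_N,\qquad\Big|\int f_t\Psi_N\Big|\le CNe_N .$$
Moreover,
$$\int f_t\,\mathcal A_n\Psi_N=\frac1R\frac d{dt}\int f_t\Psi_N-\frac1R\int f_t\,\mathcal L\Psi_N .$$
Multiply this identity by $m$ and integrate by parts in time. The factor $1/R$ cancels the bound on $m'$, and we obtain
$$\int_0^1m^2\,dt\le CN^2\int_0^1e_N\,dt+\frac{C_N}R .$$

Since $\eta>0$, (2.5) and Lemma 3.2 give $\sum_{N\text{ dyadic}}N^4\int_0^1e_N^2\,dt\le C$. Averaging the previous inequality over $M$ admissible dyadic values of $N$ yields
$$\int_0^1m^2\,dt\le\frac C{\sqrt M}+\frac{C_M}R \tag{4.2}$$
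for all large $n$, uniformly in $f\in\mathcal B$.

*Step 2.* Polynomials separate the elements of $L^p$. Together with (2.6), the usual compactness argument shows the following. For each $\varepsilon>0$ there are finitely many centred polynomials $\psi_i$ such that, for all $g$,
$$\Big\|g-\int g\Big\|_1\le\varepsilon(\|g\|_p+[g])+\sum_i\Big|\int\psi_ig\Big| .$$
Apply this to $g=f_t$, integrate in time and use (4.2). Take the limits $n\to\infty$, $R\to\infty$, $M\to\infty$ and $\varepsilon\to0$, in this order. The result is
$$\lim_{R\to\infty}\ \sup_{f\in\mathcal B}\int_0^1\|S_tf-1\|_1\,dt=0 .$$

The choice $f=\rho_R$ proves (i). Since $\|S_tf-\rho_R\|_1$ is nonincreasing in $t$, it tends to zero for every fixed $t>0$, uniformly on $\mathcal B$. This is (ii).

*Step 3.* Apply Itô's formula to $\langle u,A^j\Pi_Nu\rangle$ for the stationary Galerkin approximations, and let $n\to\infty$. We get
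$$\mathcal F^j_\nu(N)=\tfrac12\operatorname{Tr}(A^j\Pi_NQ)-\frac{\sigma^2}2\sum_{|k|_\infty\le N}|k|^{2j}(1+\eta|k|^2)\int(\xi_k^2-1)\rho_R .$$
Since $\rho_R\to1$ weakly in $L^p$, the sum tends to zero. ∎

**Remark 4.4.** (i) Both fluxes are directed towards small scales, where the fluctuations sustained by the rough noise absorb them. This regime is different from the dual cascade expected for purely smooth forcing.

(ii) For $\eta=0$, the density $\rho_\infty$ is a weak first integral of the Euler equation with $[\rho_\infty]<\infty$. Conclusions (i) and (iii) of Theorem 4.2 therefore hold for $\eta=0$ as well, unless a nonconstant first integral of this regularity exists. The renormalized energy misses this regularity by a logarithm. We do not know how to exclude other first integrals.

## Appendix

**Proof of Proposition 2.1.** We use the following standard estimates [BCD11], valid for $r\ge0$, $\varepsilon>0$, $t\le1$ and $n\ge2$:
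$$\|e^{-t\Lambda}v\|_{\mathcal C^{s+r}}\le Ct^{-r/2}\|v\|_{\mathcal C^s},\qquad \|vw\|_{\mathcal C^{-\delta}}\le C\|v\|_{\mathcal C^{2\delta}}\|w\|_{\mathcal C^{-\delta}},$$
$$\|(I-\Pi_n)v\|_{\mathcal C^{s-\varepsilon}}\le Cn^{-\varepsilon}\log^2n\,\|v\|_{\mathcal C^s}.$$
The logarithm in the last estimate comes from the Lebesgue constants of square partial sums.

*Step 1.* Let $z$ be the velocity solving (2.4) with $R=0$ and $z(0)=0$. In law, $z=z^0+z^1$, where $z^1\in C([0,T];H^3)$ and $z^0$ is homogeneous with independent Gaussian modes of variance at most $|k|^{-2}$. By Kolmogorov's criterion, $z\in C([0,T];\mathcal C^{-\delta/2})$, with all moments.

The Fourier coefficients of $B(\Pi_nz^0)$ are orthogonal and converge in mean square. By (2.3), their variances are at most $C\log(1+|k|)$. As in [DPD02], Gaussian moment equivalence and Besov embedding then show that $B(\Pi_nz)$ converges in $L^{10}(\Omega\times[0,T];\mathcal C^{-1-\delta})$. Call the limit $B(z)$, and set
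$$Z_T=1+\|z\|_{C([0,T];X)}+\|B(z)\|^{1/2}_{L^{10}(0,T;\mathcal C^{-1-\delta})},\qquad Z=Z_1 .$$

*Step 2.* A solution is by definition $U=z+y$, where
$$y(t)=e^{-t\Lambda}x-R\int_0^te^{-(t-s)\Lambda}B(y+z)(s)\,ds$$
and $B(y+z)$ is expanded bilinearly. The function $y$ is continuous in $X$ and has finite norm
$$\|y\|_\tau=\sup_{t\le\tau}\big(\|y(t)\|_X+t^{2\delta}\|y(t)\|_{\mathcal C^{2\delta}}\big).$$
For $s\le\tau\le1$,
$$\|B(y+z)(s)\|_{\mathcal C^{-1-\delta}}\le Cs^{-1/5}\|y\|_\tau(\|y\|_\tau+Z)+\|B(z)(s)\|_{\mathcal C^{-1-\delta}} .$$
The semigroup maps $\mathcal C^{-1-2\delta}$ into $\mathcal C^{2\delta}$ with norm at most $Ct^{-7/10}$, and into $\mathcal C^{-\delta}$ with norm at most $Ct^{-11/20}$. So the integral term has norm at most $CR\tau^{1/4}(\|y\|_\tau+Z)^2$, and it satisfies the corresponding Lipschitz bound. The contraction principle gives existence, uniqueness and part 1. The Markov property follows from uniqueness and the independence of the noise increments.

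*Step 3.* Restart the equation for $y$ at a time $t$ close to $\zeta$. On $\{\zeta\le T\}$ this gives
$$\|U(t)\|_X+2Z_{T+1}\ge cR^{-1}(\zeta-t)^{-1/4},$$
which proves part 2.

The Galerkin fixed point map is obtained by replacing $x$ with $U_n(0)$, $z$ with $\Pi_nz$, and $B$ with $\Pi_nB$. We have $\Pi_n\to I$ in the operator norm from $\mathcal C^{-1-\delta}$ to $\mathcal C^{-1-2\delta}$. By Step 1, the maps therefore converge in probability, uniformly on bounded sets, and so do their fixed points. Finitely many restarts cover any $[0,T]\subset[0,\zeta)$, which proves part 3. ∎

**Lemma A.1.** *The computations in Lemmas 3.2 and 3.3 are valid for initial densities in $C_c^\infty(E_n)$. Their conclusions extend to all the initial densities stated there.*

*Proof.* In this proof constants may depend on $n$, $R$ and $f$. The function $\varrho_t=f_te^{-|\xi|^2/2}$ is smooth, positive for $t>0$, and solves
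$$\partial_t\varrho=\operatorname{Tr}[(\Lambda+K)D^2\varrho]+\operatorname{div}(\varrho\,\Lambda\xi)-R\langle b^n,D\varrho\rangle .$$
Put $\alpha=1/(2+2\kappa)$. Since $\Lambda+K\le(1+\kappa)\Lambda$ and $\langle b^n,\xi\rangle=0$, the function $Ce^{Ct-\alpha|\xi|^2}$ is a supersolution. Comparison with the processes killed outside large balls shows that it dominates $\varrho_t$.

The coefficients are polynomials, so interior parabolic estimates give the same bound for the derivatives of $\varrho_t$, up to polynomial factors. Since $\varrho\ge0$, we also have
$$|D\varrho(\xi)|^2\le C\varrho(\xi)\sup_{|\xi'-\xi|\le1}\big(\varrho+|D^2\varrho|\big)(\xi').$$
With respect to Lebesgue measure, every integrand in the two lemmas is therefore bounded by a polynomial times $\exp[(\frac{p-1}2-p\alpha)|\xi|^2]$ or times $e^{-\alpha|\xi|^2}$. Both are integrable, because $\frac{p-1}{2}=\frac1{4\kappa}<p\alpha$. This justifies the differentiations and the integrations by parts.

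For general $f$, approximate in $L^p$ by smooth compactly supported densities. The semigroup $S_t^n$ is a contraction in $L^1$, and the functionals $\|\cdot\|_p$, $[\,\cdot\,]$ and $\int\log_-(\cdot)$ are lower semicontinuous in $L^1$. The estimates therefore pass to the limit. ∎
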